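\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\dth}{\partial_\theta}
\newcommand{\fa}{\mathfrak a}
\newcommand{\DD}{\mathbb D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}

\begin{center}
\textbf{ON THE EXISTENCE OF MIXING SOLUTIONS OF THE TWO-DIMENSIONAL EULER EQUATIONS NEAR STEADY STATES WITHOUT SYMMETRY.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abstract.-} We consider an analytic, Arnold stable steady state of the Euler equations in a simply connected plane domain, with a single nondegenerate stagnation point and a nonconstant period of rotation. We prove that it is the weak limit as $t\to\infty$ of a large class of smooth solutions whose vorticity mixes. The asymptotic profile of the vorticity can be prescribed in a dense class and need not be small. The velocity converges at the optimal rate $1/t$. To our knowledge, nonlinear inviscid damping had been obtained only for limit flows invariant under translations or rotations. The proof carries over to the Euler equations the linearization at $t=\infty$ used in \cite{HV} for the Vlasov-Poisson system.

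\section{Introduction.}

Inviscid damping is the hydrodynamical counterpart of Landau damping. If the closed streamlines of a steady flow have different periods, the flow winds a disturbance of the vorticity into a spiral. The disturbance keeps its size, but the velocity that it induces tends to zero. The linear effect goes back to Kelvin and Orr (cf. \cite{Orr}). Weak, but not strong, convergence of the vorticity is conjectured to be the typical long time behaviour of plane ideal fluids (cf. \cite{DE}, \cite{Sverak}).

Nonlinear inviscid damping was first proved in \cite{BM}, near the Couette flow. It has since been established near monotone shear flows (cf. \cite{IJ2}, \cite{MZ}) and point vortices (cf. \cite{IJ1}). Recent extensions treat vorticity that reaches the walls (cf. \cite{HIZ}) and vorticity of low regularity (cf. \cite{GL}). In all these results the limit is a shear flow or a radial flow. The linear theory also covers smooth vortices and nonmonotone shear flows (cf. \cite{BCV}, \cite{BCJ}, \cite{IJ3}), and the linearization at a dipole is studied in \cite{DJ}.

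In a general domain there are no symmetric flows, and much less is known. Arnold's conditions give Lyapunov stability (cf. \cite{AK}), and nearby solutions twist and develop filaments (cf. \cite{DEJ}). Unstable steady states attract some solutions strongly (cf. \cite{LZ}). A stable state cannot do so, because it is stable in both directions of time. As far as we know, it has been an open question whether an Arnold stable state without symmetry attracts, in the weak sense, any solution other than itself.

Let $\mathcal D\subset\mathbb R^2$ be bounded and simply connected. The equations are:
\begin{equation}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=(-\partial_2\psi,\partial_1\psi),\qquad \Delta\psi=\omega,\qquad \psi|_{\partial\mathcal D}=0. \label{Euler}
\end{equation}
We consider smooth steady solutions $\omega_e,u_e,\psi_e$ such that:
\begin{align}
&\omega_e=F(\psi_e), \label{H1}\\
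&\psi_e\text{ has only one critical point in }\overline{\mathcal D},\text{ and it is nondegenerate}, \label{H2}\\
&F'(\psi_e)\neq0\text{ in }\overline{\mathcal D},\text{ and }-\Delta+F'(\psi_e)\text{ is positive definite on }H^1_0. \label{H3}
\end{align}
Condition (\ref{H3}) includes both of Arnold's criteria. It implies (\ref{H2}) if $\mathcal D$ is convex with positively curved boundary and $\omega_e$ has one sign (cf. \cite{CC}). We denote by $(\theta,y)$ the angle and action variables of $u_e$, and by $\Omega(y)$ its angular frequency. We will prove:

\begin{theorem}\label{T1}
Suppose that $\partial\mathcal D$ and $F$ are analytic and that (\ref{H1})-(\ref{H3}) hold. Let $g_\infty(\theta,y)$ belong to all the Gevrey classes of order larger than one and have zero mean in $\theta$. Suppose that its support avoids the boundary, the stagnation point and the streamlines where $\Omega'=0$. Then (\ref{Euler}) has a smooth global solution such that
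\[
\big|\omega(t)-\omega_e-g_\infty(\theta-t\Omega(y),y)\big|+|u(t)-u_e|\le \frac Ct,\qquad t\ge1.
\]
\end{theorem}

A fuller statement is given in Theorem \ref{Tmain} and Corollary \ref{Cor}. The result is a theorem of existence with prescribed final state. It does not assert that every small perturbation of $\omega_e$ is damped.

Solutions of the Vlasov-Poisson system with prescribed behaviour at $t=\infty$ were constructed in \cite{CM} and \cite{HV}, and later in Gevrey classes in \cite{BCGIR} and \cite{IPWW}. We take our strategy from \cite{HV}. One linearizes around the freely streaming final state and integrates from $t=\infty$ in a space of rapidly decreasing functions. Linear stability controls the response of the equilibrium, and the coupling with the streaming part is shown to be a perturbation.

Three obstacles appear for the Euler equations. The field of the streaming state decays only like $1/t$, so this state must first be corrected to all orders. The corrected state has an error of order $e^{-t^s}$ with $s<1$, whereas the energy estimate allows the linearized flow to grow exponentially. Finally, there is no Fourier decomposition with which to isolate the echoes that cause this growth. We control the echoes by means of a vector field containing $t\partial_t$, which commutes with the Biot-Savart law of any domain, and by measuring the remainder simultaneously in $L^2$ and in $H^{-2}$. Vector fields of the form $\partial_y+t\Omega'\dth$ are familiar in the symmetric case (cf. \cite{WZZ}). Our expansion is of the type used in nonlinear geometric optics (cf. \cite{Ch}), and we estimate it with formal norms in the manner of \cite{BK}.

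Section 2 collects the properties of the classical linearization and explains why they are not enough. Section 3 derives the formal expansion at infinity. Section 4 states the regularity assumptions and introduces the vector fields. In Section 5 we sum the expansion and prove the basic linear estimate. Section 6 treats the nonlinear problem.

\section{The classical linearized problem.}

Let $2\pi y\in[0,2\pi y_*]$ be the area enclosed by a streamline of $u_e$. Let $\theta$ be an angle that varies uniformly along the trajectories, oriented so that $dy\wedge d\theta$ is the area form. The map $x=\sqrt{2y}(\cos\theta,\sin\theta)$ identifies $\overline{\mathcal D}$ with a closed disc $\DD$; its regularity is discussed in Lemma \ref{Lcoord}. From now on $\nabla$ is the gradient in $x$, and $\Delta$ denotes the transported Laplacian $\operatorname{div}(\mathsf A(x)\nabla)$. Here $\mathsf A$ is symmetric and positive, and in general $\Delta$ does not commute with $\dth$. The inverse $\Delta^{-1}$ is taken with Dirichlet conditions. Equation (\ref{Euler}) becomes
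\[
\partial_t\omega+\{\psi,\omega\}=0,\qquad \{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g=\partial_yf\,\dth g-\dth f\,\partial_yg .
\]
The quantities $\psi_e$, $\omega_e$ and $F'=F'(\psi_e)$ are functions of $y$, and $\Omega=\psi_e'$ does not vanish. In the original variables the nonlinearity is $\operatorname{curl}\operatorname{div}(u\otimes u)$. Hence there is a linear differential operator $\mathcal B$ of second order such that
\begin{equation}
\{f,\Delta f\}=\mathcal B(\nabla f\otimes\nabla f). \label{B}
\end{equation}
We write $\langle f\rangle$ for the mean in $\theta$. The primitive of $f-\langle f\rangle$ with zero mean is
\[
\dth^{-1}f=\frac1{2\pi}\int_0^{2\pi}(\theta'-\pi)f(\theta+\theta',y)\,d\theta' .
\]

The linearization at $\omega_e$ is
\begin{equation}
Dh+\cK h=0,\qquad D=\partial_t+\Omega\dth,\qquad \cK h=-F'\Omega\,\dth\Delta^{-1}h. \label{Lin}
\end{equation}
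Let $\|\cdot\|_0$ be the $L^2$ norm, and let $\|\cdot\|_{-1}$, $\|\cdot\|_{-2}$ be the norms of the duals of $H^1_0$ and $H^2\cap H^1_0$. Put $S_\tau h=h(\theta-\tau\Omega(y),y)$.

\begin{lemma}\label{Lstab}
(i) The evolution (\ref{Lin}) preserves a norm equivalent to $\|\cdot\|_0$.

(ii) The operator $\cT f=\Delta f-F'(f-\langle f\rangle)$ is an isomorphism from $H^2\cap H^1_0$ onto $L^2$.

(iii) For $k=1,2$ we have $\|S_\tau h\|_{-k}\le C(1+|\tau|)^k\|h\|_{-k}$ and $\|\cK h\|_{1-k}\le C\|h\|_{-k}$.
\end{lemma}

\begin{proof}
With $f=\Delta^{-1}h$, (\ref{Lin}) reads $\partial_th=-\Omega\dth(h-F'f)$. It therefore conserves Arnold's form $\int h^2/F'+\int\mathsf A\nabla f\cdot\nabla f$. This form is coercive if $F'>0$. If $F'<0$, (\ref{H3}) gives $\int|F'|f^2\le(1-c)\int\mathsf A\nabla f\cdot\nabla f$ with $c>0$. Applying the Cauchy-Schwarz inequality to $-\int hf$ we get $\int\mathsf A\nabla f\cdot\nabla f\le(1-c)\int h^2/|F'|$, so that minus the form is coercive.

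The quadratic form of $-\cT$ is $\int\mathsf A\nabla f\cdot\nabla f+\int F'(f-\langle f\rangle)^2$. It is coercive if $F'>0$. If $F'<0$ the second integral is at least $\int F'f^2$, and (\ref{H3}) applies. This gives (ii). Part (iii) follows by duality and elliptic regularity.
\end{proof}

\begin{lemma}\label{Lweak}
Let $P$ be a differential operator of order at most two, and let $|P|$ be the $C^2$ norm of its coefficients. Let $f,f_1,f_2$ be smooth and vanish on $\partial\DD$. Then
\begin{equation}
\|Pf\|_{-2}\le C|P|\,\|f\|_0,\qquad \|f\|_0\le C\|\Delta f\|_{-2}. \label{W1}
\end{equation}
If $P1=0$, then
\begin{equation}
\|\{f_1,Pf_2\}+\{f_2,Pf_1\}\|_{-2}\le C|P|\,\|\nabla f_1\|_0\|\nabla f_2\|_{L^\infty}. \label{W2}
\end{equation}
\end{lemma}

\begin{proof}
We test with a smooth function $\zeta$ vanishing on $\partial\DD$. Integrating by parts twice produces no boundary terms and gives (\ref{W1}).

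For (\ref{W2}), write $P=\partial_ip^{ij}\partial_j+p^i\partial_i$ with $p^{ij}$ symmetric, and let $X=\{\zeta,\cdot\}$. This field is divergence free and tangent to $\partial\DD$, so $Xf_1=Xf_2=0$ there. The pairing equals $\int Pf_2\,Xf_1+Pf_1\,Xf_2$. After one integration by parts, the terms with second derivatives of $f_1,f_2$ add up to
\[
-\int p^{ij}X(\partial_if_1\partial_jf_2)=\int (Xp^{ij})\,\partial_if_1\partial_jf_2 .
\]
The other terms contain $\nabla f_1\otimes\nabla f_2$ and at most two derivatives of $\zeta$.
\end{proof}

Lemma \ref{Lstab} alone cannot produce mixing solutions. The disturbance $S_tg_\infty$ does not decay, and its gradient grows like $t$. A remainder $h$ is therefore driven by a term of size $t\,|\dth\Delta^{-1}h|$. This term is responsible for the echoes, and it can cause a true loss of regularity (cf. \cite{DM}). We will show that it is small when $h$ decays fast enough and is regular in a suitable direction.

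\section{Linearization near infinity: Formal computation.}

We look for a formal solution $\psi=\psi_e+\phi$, $\omega=\omega_e+w$, with
\[
\phi=\eps^2\Phi,\qquad \Phi=\sum_{j\ge0}\eps^j\Phi_j(z,x),\qquad \eps=\frac1t,\qquad z=\theta-t\Omega(y).
\]
In this Section $z\in\mathbb T$ is an independent variable. We write $\bar f$ for the mean in $z$ and $\tilde f=f-\bar f$. The operations $\dth$, $\dth^{-1}$, $\langle\cdot\rangle$ are performed at fixed $z$. The parts $\tilde f$ will be supported in a compact union $\Sigma$ of interior streamlines on which $\Omega'\ne0$.

Let $N=\eps\partial_\eps$. By the chain rule, $D$ acts as $-\eps N+\Omega\dth$, and the gradient acts as
\[
\nabla^\sharp=\nabla+(\nabla\theta-\eps^{-1}\Omega'\nabla y)\partial_z .
\]
The bracket acts as $\{f,g\}_0-\eps^{-1}\Omega'\{f,g\}_1$, where
\[
\{f,g\}_0=\{f,g\}+\partial_yf\,\partial_zg-\partial_zf\,\partial_yg,\qquad \{f,g\}_1=\partial_zf\,\dth g-\dth f\,\partial_zg .
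\]
Let $\kappa=\Omega'^2\,\mathsf A\nabla y\cdot\nabla y$, which is positive on $\Sigma$. The relation $w=\Delta\phi$ says that $w=\tilde w+\eps^2\Delta\bar\Phi$ and
\begin{equation}
\partial_z^2\tilde\Phi=\kappa^{-1}(\tilde w-\eps r),\qquad r=P_1\partial_z\tilde\Phi+\eps P_2\tilde\Phi . \label{F1}
\end{equation}
Here $P_i$ is an operator of order $i$ in $(z,x)$ whose coefficients depend only on $x$.

The oscillating part of the Euler equation is
\begin{equation}
\Omega\dth\tilde w=\eps(N\tilde w+\widetilde{\cM}), \label{Osc}
\end{equation}
where
\[
\cM=\Omega'\{\Phi,w\}_1+\eps\cM_0,\qquad \cM_0=F'\Omega(\dth+\partial_z)\Phi-\{\Phi,w\}_0 .
\]
By (\ref{B}), its mean part is
\begin{equation}
\Omega\dth(\Delta\bar\Phi-F'\bar\Phi)=\eps(N+2)\Delta\bar\Phi-\cS,\qquad \cS=\mathcal B\big(\overline{U\otimes U}\big),\quad U=\eps\nabla^\sharp\Phi . \label{Mean}
\end{equation}

We put these equations in a form suitable for iteration. Define
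\[
V=\Omega^{-1}\dth^{-1}(N\tilde w+\widetilde\cM),\qquad \cM_1=\Omega'\{\Phi,V+\eps\Delta\bar\Phi\}_1+\cM_0 ,
\]
and consider the equation
\begin{equation}
\tilde w=g_\infty(z,y)+\eps V-\eps(N+1)^{-1}\langle\widetilde{\cM}_1\rangle . \label{F2}
\end{equation}
It implies (\ref{Osc}). Indeed, it gives $w=\langle\tilde w\rangle+\eps(V+\eps\Delta\bar\Phi)$. Since $\langle\{\Phi,\langle\tilde w\rangle\}_1\rangle=0$, we have $\langle\cM\rangle=\eps\langle\cM_1\rangle$. Hence $\langle N\tilde w+\widetilde\cM\rangle=0$, and (\ref{Osc}) follows on applying $\Omega\dth$ to (\ref{F2}).

Equation (\ref{Mean}) can be solved only if $\langle\cS\rangle$ is divisible by $\eps$. The identity $\{f,g\}=\dth(g\,\partial_yf)-\partial_y(g\,\dth f)$ yields
\[
\langle\cS\rangle=-\partial_y\big\langle\overline{\tilde w\,(\dth+\partial_z)\tilde\Phi}\big\rangle+\eps^2\langle\{\bar\Phi,\Delta\bar\Phi\}\rangle .
\]
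Let $\varrho=\overline{r\,\partial_z\tilde\Phi}$. By (\ref{F1}), $\overline{\tilde w\,\partial_z\tilde\Phi}=\eps\varrho$. Integrating by parts on the torus of the variables $(z,\theta)$,
\[
\big\langle\overline{\tilde\Phi\{\Phi,w\}_1}\big\rangle=\big\langle\overline{w\{\tilde\Phi,\bar\Phi\}_1}\big\rangle=\eps\langle\varrho\,\dth\bar\Phi\rangle .
\]
We also have $\langle\overline{\tilde w\,\dth\tilde\Phi}\rangle=-\langle\overline{\tilde\Phi\,\dth\tilde w}\rangle$, and here we substitute (\ref{Osc}). It follows that $\langle\cS\rangle=\eps\cS_1$, with
\begin{align*}
\cS_1&=-\partial_y\Pi+\eps\langle\{\bar\Phi,\Delta\bar\Phi\}\rangle,\\
\Pi&=\langle\varrho\rangle-\Omega^{-1}\big\langle\overline{\tilde\Phi N\tilde w}+\eps\Omega'\varrho\,\dth\bar\Phi+\eps\overline{\tilde\Phi\cM_0}\big\rangle .
\end{align*}
Therefore, if (\ref{F1}) and (\ref{F2}) hold, (\ref{Mean}) is a consequence of
\begin{equation}
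\bar\Phi=\cT^{-1}\Big(\Omega^{-1}\dth^{-1}\big(\eps(N+2)\Delta\bar\Phi-\cS\big)+(N+2)^{-1}\cS_1\Big). \label{F3}
\end{equation}
To see this, apply $\cT$, and then take separately the mean in $\theta$ and the derivative $\Omega\dth$.

The system (\ref{F2}), (\ref{F1}), (\ref{F3}) is triangular. In particular, on the right side of (\ref{F3}) the unknown $\bar\Phi$ always comes with a factor $\eps$. The coefficients $\Phi_j$ are thus determined recursively, and $\kappa\partial_z^2\Phi_0=g_\infty$. Notice that the mean flow $\bar\Phi$ is not confined to $\Sigma$.

\section{Gevrey assumptions for $\omega_e$ and $g_\infty$ and some consequences.}

A function on a compact set belongs to $G^\sigma$ if $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!^\sigma$ for some $C$. We put $G^{1+}=\bigcap_{\sigma>1}G^\sigma$. This class is stable under products, composition and inversion of diffeomorphisms. By the Denjoy-Carleman theorem it contains cutoff functions.

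\medskip
\textbf{Assumptions (A):}
\begin{itemize}
\item The curve $\partial\mathcal D$ is analytic, $F$ is analytic near the range of $\psi_e$, and (\ref{H1})-(\ref{H3}) hold.
\item The function $g_\infty$ belongs to $G^{1+}$, and $\langle g_\infty\rangle=0$.
\item The support of $g_\infty$ lies in $\Sigma=\{y\in I\}$, where $I\subset(0,y_*)$ is compact and $\Omega'\neq0$ on $I$.
\end{itemize}

\begin{lemma}\label{Lcoord}
The angle $\theta$ can be chosen so that the identification of $\overline{\mathcal D}$ with $\DD$ is a diffeomorphism of class $G^{1+}$. The function $\Omega$ is analytic on $[0,y_*]$.
\end{lemma}

\begin{proof}
The function $\psi_e$ is analytic up to the boundary (cf. \cite{Morrey}). By \cite{Vey}, near its critical point there are analytic, area preserving coordinates in which $\psi_e$ is an analytic function of $|x|^2$. They define $\theta$ for small $y$. Away from the critical point $y$ is analytic, and we obtain an analytic angle by measuring the time of travel from a fixed gradient line of $\psi_e$. The two angles differ by an analytic function of $y$, which we truncate with a cutoff in $G^{1+}$.
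\end{proof}

We now fix $\sigma>1$. Constants denoted by $C$ may depend on $\sigma$, and those denoted by $C_*$ do not. The symbol $\fa_j$ stands for $C^{j+1}j!^\sigma$, with a constant $C$ that may increase from line to line. Thus $\fa_{j+1}$ and $\sum_i\binom ji\fa_i\fa_{j-i}$ are again of the form $\fa_j$.

Let $\chi(y)\in G^{1+}$ equal one near $I$ and have compact support in $(0,y_*)\cap\{\Omega'\ne0\}$. We define
\[
a=-\chi\Omega/\Omega',\quad b=1-\chi,\qquad Z_1=t\partial_t+a\partial_y,\quad Z_2=ab\,\partial_y,\quad Z_3=\dth .
\]
These fields are tangent to $\partial\DD$. The first two annihilate $\theta-t\Omega(y)$ near $\Sigma$. A direct computation gives
\[
[D,Z_1]=\chi D+\tfrac1t(bZ_1-Z_2),\quad [D,Z_2]=\chi bD-\tfrac\chi t(bZ_1-Z_2),\quad [D,Z_3]=0 .
\]
We write these relations as
\begin{equation}
DZ_j=\hat Z_jD+\frac1t\sum_lc_{jl}(y)Z_l,\qquad \hat Z_j=Z_j+d_j(y). \label{Comm}
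\end{equation}

A \emph{word} is a product $W=Z_{j_1}\cdots Z_{j_k}$, and we put $|W|=k$ and $\hat W=\hat Z_{j_1}\cdots\hat Z_{j_k}$. A \emph{string} of length $n$ is an operator $Y=t^{-m}\nabla^mW$ with $m+|W|=n$, and $\hat Y=t^{-m}\nabla^m\hat W$. A string has $n$ letters, $m$ of which equal $t^{-1}\nabla$. If $J$ is a set of letters, $Y_J$ or $W_J$ is obtained by keeping only these, in the same order.

Tensors are measured in the Euclidean norm. Its invariance under rotations gives
\begin{equation}
|\dth\nabla^mf-\nabla^m\dth f|\le m|\nabla^mf|,\qquad \nabla^m\dth f\cdot\nabla^mf=\tfrac12\dth|\nabla^mf|^2 . \label{Rot}
\end{equation}
For $t\ge1$ we define
\[
[f]_{n,X}=\max_{Y\text{ of length }n}\|Yf(t)\|_X,\qquad [f]_n=[f]_{n,L^2},\qquad |f|_{n,k}=\max_{|W|=n}\|Wf(t)\|_k ,
\]
where $k=0$ or $k=-2$. Leibniz's rule gives $[fg]_n\le\sum_j\binom nj[f]_{j,L^\infty}[g]_{n-j}$. We call a family of functions $c_J(x)$ \emph{admissible} if $|\nabla^lc_J|\le\fa_{|J|+l}$ for all $l$.

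\begin{lemma}\label{Lleib}
(i) Let $P$ be an operator of order $k\le2$ with coefficients in $G^\sigma(\DD)$. Then
\[
WP=\sum_JP_JW_{J^c},\qquad \hat W=\sum_Jc_JW_{J^c},\qquad P_\emptyset=P,\quad c_\emptyset=1 .
\]
The $P_J$ have order at most $k$, and $P_J1=0$ if $P1=0$. Their coefficients and the $c_J$ are admissible.

(ii) Both $Y\{f,g\}$ and $\hat Y\{f,g\}$ have the form $\sum e_{J_1}\{Y_{J_2}f,Y_{J_3}g\}$, summed over the partitions of the letters into three sets. Here $e_\emptyset=1$, $|e_J|\le\fa_{|J|}$, and $|e_J|\le C_*$ if $|J|=1$. If $Y$ is a word, the $e_J$ are admissible.

(iii) Let $W^{i,l}$ be obtained from $W$ by replacing its $i$-th letter by $Z_l$. Then
\begin{equation}
DW=\hat WD+\frac1t\sum_{i,l}c_{j_il}W^{i,l}+\frac1t\sum_{i,l}\ \sum_{\emptyset\ne J\subset\{1,\dots,i-1\}}c^{i,l}_J\,W^{i,l}_{J^c}, \label{DW}
\end{equation}
with admissible $c^{i,l}_J$.
\end{lemma}

\begin{proof}
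The formulas are Leibniz's rule. In (i), $P_J$ is the iterated commutator of the letters in $J$ with $P$, and $c_J=\hat W_J1$. In (ii) we use the identity
\[
c\,\partial_y\{f,g\}=\{c\,\partial_yf,g\}+\{f,c\,\partial_yg\}-c'\{f,g\},\qquad c=c(y),
\]
and the fact that $t\partial_t$, $\dth$, $\nabla$ are derivations of the bracket. In (iii) we iterate (\ref{Comm}), and $c_J^{i,l}=t\,\hat W_J(c_{j_il}/t)$.

In every case the coefficients arise from $|J|$ successive applications of first order operators taken from a finite list with coefficients in $G^\sigma$. The norms $\|c\|_\lambda=\sum_l\lambda^l\|\nabla^lc\|_{L^\infty}/l!^\sigma$ are submultiplicative. For small $\lambda_0$, each of these operators has norm at most $C(\lambda-\lambda')^{-\sigma}$ from $\|\cdot\|_\lambda$ to $\|\cdot\|_{\lambda'}$, if $\lambda_0/2\le\lambda'<\lambda\le\lambda_0$. Going from $\lambda_0$ to $\lambda_0/2$ in $|J|$ equal steps gives the bounds.
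\end{proof}

\begin{lemma}\label{Lell}
There is $t_*\ge1$ such that, if $t\ge t_*$ and $f(t,x)$ is smooth and vanishes on $\partial\DD$,
\begin{align}
[f]_{n,H^2}&\le C[\Delta f]_n+\sum_{j=1}^n\binom nj\fa_j[f]_{n-j,H^2}, \label{E1}\\
|f|_{n,0}&\le C|\Delta f|_{n,-2}+\sum_{j=1}^n\binom nj\fa_j|f|_{n-j,0}. \label{E2}
\end{align}
Estimate (\ref{E1}) also holds if only words in $Z_3$ are used.
\end{lemma}

\begin{proof}
Since $Wf$ vanishes on $\partial\DD$, Lemma \ref{Lleib}(i) and (\ref{W1}) give (\ref{E2}). Now let $G=t^{-m}\nabla^mWf$ with $m+|W|=n$. By the same Lemma, $\|\Delta G\|_0$ is bounded by the right side of (\ref{E1}). If $m=0$ we conclude with the $H^2$ estimate for the Dirichlet problem.

If $m\ge1$ we apply to the components of $G$ the inequality
\[
\|G\|_{H^2}\le C\big(\|\Delta G\|_0+\|\dth G\|_{H^1}+\|G\|_{H^1}\big).
\]
It requires no boundary condition. It is the usual estimate in the interior, and near $\partial\DD$ one expresses $\partial_y^2G$ by means of $\Delta G$. By (\ref{Rot}), the last two terms are at most $Ct^{-1}([f]_{n,H^2}+n[f]_{n-1,H^2})$. The first of these is absorbed if $t_*$ is large, and the second is of the type $j=1$.
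\end{proof}

\section{Construction of the asymptotic solution and of the linear estimates at $t=\infty$.}

We begin by turning the formal series of Section 3 into a function.

\begin{theorem}\label{Tapp}
Suppose that Assumptions (A) hold and let $\sigma>1$. There is a smooth function $\phi$ on $[1,\infty)\times\DD$, vanishing on $\partial\DD$, with the following properties. Put $w=\Delta\phi$ and $\cR=Dw+\cK w+\{\phi,w\}$. Then
\begin{gather}
|w-S_tg_\infty|+|\nabla\phi|\le Ct^{-1},\qquad |\phi|+|\dth\phi|\le Ct^{-2}, \label{A1}\\
[\cR]_{n,L^\infty}\le\fa_n\exp(-ct^{1/\sigma}),\qquad c>0. \label{A2}
\end{gather}
For every string $Y$ of length $j$ and every function $G$,
\begin{equation}
|\nabla Y\phi|\le\frac{\fa_j}t,\qquad |\{Y\phi,G\}|\le\frac{\fa_j}t\big(|\dth G|+t^{-1}|\nabla G|\big). \label{A3}
\end{equation}
If $j\le1$ and $t$ is large, $\fa_j$ can be replaced here by $C_*$. Finally, there are functions $\alpha,\beta$ such that for every $f$
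\begin{equation}
\{f,w\}=\alpha\,t\dth f+\beta\cdot\nabla f,\qquad [\alpha]_{n,L^\infty}+[\beta]_{n,L^\infty}\le\fa_n . \label{A4}
\end{equation}
\end{theorem}

The proof uses some spaces of formal series. For a function on $\mathbb T\times\DD$ and $k=0,1,2$ we set
\[
\lceil f\rceil_{n,k}=\max_{m+i+l=n}t_*^{-m}\|\nabla^m\dth^i\partial_z^lf\|_{H^k(\mathbb T\times\DD)} .
\]
For $0\le\ell\le2$, let $B^k_\ell$ be the Banach space of the series $f=\sum\eps^jf_j$ with finite norm
\[
\sum_{j,n\ge0}\frac{\rho^j\lambda^n\,j!}{(2j+n+\ell)!^\sigma}\,\lceil f_j\rceil_{n,k} .
\]
Clearly $B^k_\ell\subset B^k_{\ell+1}$. We take $\lambda$ so small that $g_\infty$ and the finitely many coefficients in Section 3 belong to $B^2_0$. Coefficients that act only on functions supported in $\Sigma$ are first multiplied by $\chi$.

\begin{lemma}\label{Lcalc}
If $\lambda$ is small, the following maps are bounded uniformly in $\rho\in(0,1]$:

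(i) the product $B^2_\ell\times B^k_\ell\to B^k_\ell$, and $(f,g)\mapsto(N+2)^{-1}(fNg)$ from $B^2_0\times B_0^2$ to $B^2_0$;

(ii) $N$ and the first derivatives from $B^k_\ell$ to $B^k_{\ell+1}$, and the first derivatives from $B^{k+1}_\ell$ to $B^k_\ell$;

(iii) the two means, $\dth^{-1}$ and $\partial_z^{-1}$, on each $B^k_\ell$;

(iv) $\cT^{-1}:B^0_0\to B^2_0$, on series independent of $z$.

\noindent Moreover, $\eps:B^k_{\ell+1}\to B^k_\ell$ and $\eps(N+1)^{-1}:B^k_{2}\to B^k_0$ have norm at most $\rho$.
\end{lemma}

\begin{proof}
In three dimensions $H^2\cdot H^k\subset H^k$. Write $j=j_1+j_2$, $n=n_1+n_2$, $d_i=2j_i+n_i$, $d=d_1+d_2$, and suppose that $d_1\le d_2$. Then
\[
\binom j{j_1}\binom n{n_1}\frac{(d_1+\ell)!^\sigma(d_2+\ell)!^\sigma}{(d+\ell)!^\sigma}\le\binom d{d_1}^{1-\sigma}(d_1+\ell+1)^{\ell\sigma}\le C,
\]
because $\binom d{d_1}\ge2^{d_1}$. This bounds the product. The second map in (i) only adds a factor $j_2/(j+2)\le1$.

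Part (ii) and the last assertion are read off from the weights. For the Cartesian derivatives one also uses that $[\dth,\partial_1]$ and $[\dth,\partial_2]$ are Cartesian derivatives, so that $\lceil\partial_1f\rceil_{n,k}\le t_*\sum_i\binom ni\lceil f\rceil_{n+1-i,k}$; the same holds for $\partial_2$, and with $\lceil f\rceil_{n-i,k+1}$ on the right. These sums are controlled by
\begin{equation}
\binom ni\,i!^\sigma(d-i)!^\sigma\le d!^\sigma,\qquad i\le n\le d. \label{Bin}
\end{equation}
The maps in (iii) are weighted averages of translations and rotations.

For (iv), we apply (\ref{E1}) at $t=t_*$, with words in $Z_3$, to $\Delta f=\cT f+F'(f-\langle f\rangle)$. We use $\lceil f\rceil_{n,0}\le C\lceil f\rceil_{n-1,2}$ for $n\ge1$, and Lemma \ref{Lstab}(ii) for $n=0$. This gives
\[
\lceil f\rceil_{n,2}\le C\lceil\cT f\rceil_{n,0}+\sum_{i=1}^n\binom ni\fa_i\lceil f\rceil_{n-i,2}.
\]
We multiply by the weights and add up to a finite $n$. By (\ref{Bin}) the last sum is absorbed if $\lambda$ is small.
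\end{proof}

\begin{lemma}\label{Lformal}
For every $\sigma>1$ the coefficients of the formal solution satisfy
\[
|\partial_{z,x}^\alpha\Phi_j|\le C^{j+|\alpha|+1}j!^\sigma|\alpha|!^\sigma .
\]
They vanish on $\partial\DD$ and are independent of $z$ outside $\Sigma$.
\end{lemma}

\begin{proof}
We take as unknown $(\tilde w,\Theta,\bar\Phi)\in(B^2_0)^3$, where $\Theta=\partial_z^2\tilde\Phi$. The first two components have zero mean in $z$ and are supported in $\Sigma$, and the third is independent of $z$. Lemma \ref{Lcalc} shows successively that the following expressions are bounded polynomial functions of the unknown:
\begin{gather*}
\Phi,\ \partial_z\Phi,\ w,\ U\in B^2_0;\qquad r,\ \varrho\in B^2_1\cap B^1_0;\qquad \cM_0,\ \cM,\ V\in B^2_1;\qquad \cM_1\in B^2_2;\\
\cS\in B^0_0;\qquad (N+2)^{-1}\Pi\in B^1_0;\qquad (N+2)\Delta\bar\Phi,\ \{\bar\Phi,\Delta\bar\Phi\}\in B^0_1 .
\end{gather*}
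For the last one we use (\ref{B}). By the final assertion of Lemma \ref{Lcalc}, equations (\ref{F2}), (\ref{F1}), (\ref{F3}) take the form
\[
\tilde w=g_\infty+O(\rho),\qquad \Theta=\kappa^{-1}\tilde w+O(\rho),\qquad \bar\Phi=\mathcal Q(\tilde w,\Theta)+O(\rho).
\]
Here $\mathcal Q$ is a bounded quadratic map. Each $O(\rho)$ is a polynomial map without constant term whose multilinear coefficients have norm at most $C\rho$. We substitute the first equation into the second, and both into the third. For small $\rho$ the result is a contraction on the unit ball centred at $(g_\infty,\kappa^{-1}g_\infty,\mathcal Q(g_\infty,\kappa^{-1}g_\infty))$.

The fixed point is the formal solution, which does not depend on $\sigma$. Since $(2j+n)!^\sigma/j!\le C^{j+n}j!^{2\sigma-1}n!^\sigma$ and $\sigma>1$ is arbitrary, the Lemma follows from Sobolev's inequality.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{Tapp}]
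Let $\vartheta\in G^{1+}$ vanish on $(-\infty,1]$ and equal one on $[2,\infty)$. With $t_j=L(j+1)^\sigma$ we define
\[
\phi=t^{-2}\sum_{j\ge0}\vartheta(t/t_j)\,t^{-j}\,\Phi_j(\theta-t\Omega(y),x).
\]
Regard the $j$-th summand as a function of $(\log t,z,x)$. By Lemma \ref{Lformal} and the inequality $j^i\le e^ji!$, its derivatives of order $n$ are at most $4^{-j}\fa_n$ if $L$ is large. For $j\ge1$ they are also at most $4^{-j}\fa_n/t$.

In these variables $Z_1,Z_2,Z_3$ and $t^{-1}\nabla$ act as vector fields whose coefficients are in $G^\sigma$, uniformly for $t\ge1$. For $Z_1$ and $Z_2$ this is because they annihilate $z$ near $\Sigma$. The argument of Lemma \ref{Lleib} therefore bounds $[t^2\phi]_{n,L^\infty}$ and $[w]_{n,L^\infty}$ by $\fa_n$, and (\ref{A1}) follows.

Near $\Sigma$ we obtain $|\nabla Y\phi|\le\fa_j/t$ and, by (\ref{Rot}), $|\dth Y\phi|\le\fa_j/t^2$. Outside $\Sigma$ there is no dependence on $z$, and $|\nabla Y\phi|\le\fa_j/t^2$. This proves (\ref{A3}). For $j\le1$ and large $t$ the constant is determined by $\Phi_0$, which is independent of $\sigma$.

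To prove (\ref{A4}) we split $w=\tilde w+\bar w$. With derivatives taken in the physical variables,
\[
\{f,w\}=-(t^{-1}\partial_y\tilde w)\,t\dth f+\dth\tilde w\,\partial_yf+\{f,\bar w\}.
\]
Each coefficient is a function of $(\log t,z,x)$ of the type just considered.

Finally, let $j_0$ be the number of indices with $2t_j<t$, so that $j_0\ge ct^{1/\sigma}$ for large $t$. The residual $\cR$ consists of terms linear in the $j$-th summand and of terms bilinear in the summands $j,j'$; we put $j'=0$ in the linear case. They carry powers $t^{-q}$ with $j+j'\le q\le j+j'+4$. For $q<j_0$ all the cutoffs involved equal one near $t$, and these terms cancel because $\Phi$ is a formal solution. The others have $j+j'\ge j_0-4$, and any string of length $n$ applied to one of them is at most $4^{-j-j'}\fa_n$. Adding them gives (\ref{A2}).
\end{proof}

We next choose the weights for the remainder. Only finitely many constants $C_*\ge1$ occur in the paper, and none of them depends on the parameters that we now define. Let $K$ be $16$ times the largest of them, and fix
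\begin{equation}
\eta=\frac1{20K},\qquad s=1-\frac\eta{24},\qquad 1<\sigma<\frac1s . \label{Par}
\end{equation}
We define
\[
\mu_n(t)=\min_{\nu\ge Kn}(\nu/e)^{\nu/s}t^{-\nu},\qquad M_n(t)=t^{\eta n}\,n!^\sigma\mu_n(t),\qquad \gamma_n(t)=\frac{Kn}{4t}+\frac{t^{s-1}}2 .
\]
From now on $t\ge t_0$, where $t_0$ is large and independent of $n$.

\begin{lemma}\label{Lweights}
We have $\mu_n\ge\mu_0=e^{-t^s/s}$, with equality if $Kn\le t^s$. Moreover,
\begin{gather}
-\partial_tM_n\ge\gamma_nM_n, \label{M1}\\
\sum_{j\ge1}\binom nj\fa_jM_{n-j}\le Ct^{-\eta}M_n,\qquad \sum_{j\ge2}\binom nj\fa_jM_{n-j+1}\le Cn\,t^{-\eta}M_n, \label{M2}\\
\sum_{j=0}^n\binom njM_jM_{n-j}\le C\mu_0M_n,\qquad \sum_{0\le k<n/2}\binom n{k+1}M_{k+2}M_{n-k}\le Cn\,t\,\mu_0M_n, \label{M3}\\
(n+1)M_n\le M_{n+1},\qquad\text{and}\qquad M_{n+1}\le t^{5/4}M_n\ \text{ if }\ n\le t^{1+\eta}. \label{M4}
\end{gather}
\end{lemma}

\begin{proof}
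The function $\frac\nu s(\log\nu-1)-\nu\log t$ is convex in $\nu$ and has its minimum at $t^s$. Hence $\log\mu_n$ is its value at $\nu=\max(Kn,t^s)$. It is convex and nondecreasing in $n$, and $-t\partial_t\log\mu_n=\max(Kn,t^s)$. This gives the first assertion, (\ref{M1}), and the first inequality in (\ref{M4}).

By (\ref{Bin}), $\binom njj!^\sigma M_{n-j}\le t^{-\eta j}M_n$. Together with $\binom nj\le n\binom n{j-1}$, this gives (\ref{M2}).

Convexity yields $\mu_j\mu_{n-j}\le\mu_0\mu_n$ and $\mu_{k+2}\mu_{n-k}\le\mu_2\mu_n=\mu_0\mu_n$. The terms in (\ref{M3}) are thus at most
\[
\binom nj^{1-\sigma}\mu_0M_n\qquad\text{and}\qquad n(k+2)^{2\sigma}\binom nk^{1-\sigma}t^{2\eta}\mu_0M_n
\]
respectively. We add them using $\binom nk\ge2^k$ for $k\le n/2$.

For $n\le t^{1+\eta}$ we have $\mu_{n+1}/\mu_n\le(2Kt^{1+\eta-s})^{K/s}$. By (\ref{Par}),
\[
\eta+\sigma(1+\eta)+K(1+\eta-s)/s<6/5,
\]
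and the last inequality follows.
\end{proof}

The stability of $\omega_e$ enters the estimate of the remainder through the next result. For a finite family of functions, a norm means the maximum of the norms of its members.

\begin{proposition}\label{Plin}
Let $H=(H_i)$ and $E=(E_i)$ be finite families of smooth functions on $[t_1,t_2]\times\DD$, with $t_1\ge t_0$ and $H(t_2)=0$. Suppose that
\[
DH+\cK H=t^{-1}\mathcal C(y)H+E,\qquad \|E(t)\|_{-2}\le(1+n/t)\,t^{-2+\eta/2}M_n(t),
\]
where each row of the matrix $\mathcal C$ is formed by adding at most $3n$ of the functions $c_{jl}$. Then $\|H(t)\|_{-2}\le Ct^{-2+3\eta/4}M_n(t)$, with $C$ independent of $n,t_1,t_2$.
\end{proposition}

\begin{proof}
Multiplication by $\mathcal C$ has norm at most $C_*n$ for $\|\cdot\|_{-1}$, for $\|\cdot\|_{-2}$ and for the conserved norm of Lemma \ref{Lstab}(i). By (\ref{M1}), for $\tau\ge t$,
\[
(\tau/t)^{C_*n}M_n(\tau)\le(t/\tau)^ne^{-(\tau^s-t^s)/2}M_n(t).
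\]
Since $\int_t^\infty\frac n\tau(t/\tau)^nd\tau\le1$, it follows that for $k=0,1,2$ and $p\le0$
\begin{equation}
\int_t^\infty\Big(\frac\tau t\Big)^{C_*n}(1+\tau-t)^k\Big(1+\frac n\tau\Big)\tau^pM_n(\tau)\,d\tau\le Ct^{p+(k+1)(1-s)}M_n(t). \label{Int}
\end{equation}

Write $H=H^1+H^2+H^3$, where the three families vanish at $t_2$ and solve
\begin{gather*}
DH^1=t^{-1}\mathcal CH^1+E,\qquad DH^2=t^{-1}\mathcal CH^2-\cK H^1,\\
(D+\cK)H^3=t^{-1}\mathcal CH^3-\cK H^2 .
\end{gather*}
The matrix $\mathcal C(y)$ commutes with $S_\tau$. For fixed $t$, Gronwall's inequality applied to $\tau\mapsto S_{t-\tau}H^1(\tau)$ gives
\[
\|H^1(t)\|_{-2}\le C\int_t^{t_2}(\tau/t)^{C_*n}(1+\tau-t)^2\|E(\tau)\|_{-2}\,d\tau .
\]
Put $p=-2+\eta/2$. By (\ref{Int}), $\|H^1\|_{-2}\le Ct^{p+3(1-s)}M_n$. By Lemma \ref{Lstab}(iii) the same bound holds for $\|\cK H^1\|_{-1}$, and the same argument with $k=1$ gives $\|H^2\|_{-1}\le Ct^{p+5(1-s)}M_n$. This in turn bounds $\|\cK H^2\|_0$. Lemma \ref{Lstab}(i), Gronwall's inequality and (\ref{Int}) with $k=0$ then give $\|H^3\|_0\le Ct^{p+6(1-s)}M_n$. Since $6(1-s)=\eta/4$, the proof is complete.
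\end{proof}

\section{Nonlinear problem: On the existence of mixing solutions.}

\begin{theorem}\label{Tmain}
Suppose that Assumptions (A) hold. There is a solution $\omega\in C^\infty(\mathbb R\times\overline{\mathcal D})$ of (\ref{Euler}) such that, for $t\ge1$,
\begin{gather}
\|\omega(t)-\omega_e-g_\infty(\theta-t\Omega(y),y)\|_{L^\infty}+\|u(t)-u_e\|_{L^\infty}\le Ct^{-1}, \label{R1}\\
\|\psi(t)-\psi_e\|_{L^\infty}+\|u(t)\cdot\nabla\psi_e\|_{L^\infty}\le Ct^{-2}. \label{R2}
\end{gather}
The solutions $\omega^\delta$ obtained for the profiles $\delta g_\infty$ satisfy $\omega^\delta(0)\to\omega_e$ in $C^\infty(\overline{\mathcal D})$ as $\delta\to0$.
\end{theorem}

\begin{corollary}\label{Cor}
Suppose that the first of Assumptions (A) holds and that $\Omega$ is not constant. Then the profiles allowed in Theorem \ref{Tmain} are dense in $\{g\in L^2:\langle g\rangle=0\}$. Every $C^\infty$ neighbourhood of $\omega_e$ contains initial data for which
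\[
\omega(t)\rightharpoonup\omega_e\ \text{ in }L^2,\qquad c\,t^{-1}\le\|u(t)-u_e\|_{L^2}\le Ct^{-1}\ \text{ for large }t,
\]
with $c>0$, and for which no sequence $\omega(t_k)$ with $t_k\to\infty$ converges strongly in $L^2$.
\end{corollary}

\begin{remark}
As an example, take $F(\psi)=e^\psi$. Conditions (\ref{H1})-(\ref{H3}) then hold in every convex analytic domain with positively curved boundary. In a disc $\Omega$ is strictly monotone, so it is not constant in nearby domains. In the proof, (\ref{H3}) is used only through parts (i) and (ii) of Lemma \ref{Lstab}. We do not claim that the solution is unique, or that the regularity required of $g_\infty$ is optimal.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Tmain}]
We use Theorem \ref{Tapp} with the exponent $\sigma$ of (\ref{Par}).

\emph{Step 1: Truncated problems.} For $T\ge t_0$ we solve the forced equation
\[
\partial_t\omega+\{\Delta^{-1}\omega,\omega\}=\vartheta(t/T)\cR,\qquad \omega=\omega_e+w\ \text{ for }t\ge2T .
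\]
In a smooth, simply connected plane domain this equation has a global smooth solution for smooth data and forces (cf. \cite{Kato}, \cite{Temam}). For $t\le T$ it is the Euler equation. Put $h=\omega-\omega_e-w$, $\xi=\Delta^{-1}h$ and $\cR_T=(1-\vartheta(t/T))\cR$. Then $h=0$ for $t\ge2T$, and
\begin{equation}
Dh+\cK h=-\mathcal N,\qquad \mathcal N=\{\phi,h\}+\{\xi,w\}+\{\xi,h\}+\cR_T . \label{Rem}
\end{equation}
Since $1/\sigma>s$, (\ref{A2}) implies $[\cR_T]_n\le t^{-2}M_n$, uniformly in $T$.

Fix an integer $n_*>(2T)^{1+\eta}+4$. Suppose that on an interval $[t_1,2T]$, with $t_1\ge t_0$,
\begin{equation}
[h]_n\le M_n,\qquad |h|_{n,-2}\le t^{-2+\eta}M_n,\qquad 0\le n\le n_* . \label{Boot}
\end{equation}
We will show that both inequalities then hold with a factor $1/2$. These are finitely many continuous functions of time that vanish at $2T$, so it will follow that (\ref{Boot}) holds on $[t_0,2T]$. Neither $t_0$ nor the constants below depend on $T$, $t_1$, $n$ or $n_*$. We use (\ref{M2}) repeatedly to sum the terms produced by Leibniz's rule.

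\emph{Step 2: The stream function.} Lemma \ref{Lell}, (\ref{M2}) and induction on $n$ give
\begin{equation}
[\xi]_{n,H^2}\le CM_n,\qquad |\xi|_{n,0}\le Ct^{-2+\eta}M_n . \label{S1}
\end{equation}
For a word we interpolate between these bounds. For a string with $m\ge1$ we have $\|Y\xi\|_{H^1}\le Ct^{-1}[\xi]_{n-1,H^2}$. Using also Lemma \ref{Lleib}(i), we obtain
\begin{equation}
[\xi]_{n,H^1}+[P\xi]_n\le Ct^{-1+\eta/2}M_n \label{S2}
\end{equation}
for any fixed first order operator $P$ with coefficients in $G^\sigma$.

\emph{Step 3: The weak norm.} Let $|W|=n$. By Lemma \ref{Lleib}, $W(\{\phi,\Delta\xi\}+\{\xi,\Delta\phi\})$ is the sum, over the partitions of the letters into four sets, of
\[
e_{J_1}\Big(\{W_{J_2}\phi,\Delta_{J_3}W_{J_4}\xi\}+\{W_{J_4}\xi,\Delta_{J_3}W_{J_2}\phi\}\Big).
\]
By (\ref{W2}), (\ref{A3}) and (\ref{S2}), its norm $\|\cdot\|_{-2}$ is at most $Ct^{-1}\cdot t^{-1+\eta/2}M_n$.

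For the quadratic term we use $\|\{f,G\}\|_{-2}\le C\|f\|_{H^2}\|G\|_0$, which follows from $\int\zeta\{f,G\}=\int G\{\zeta,f\}$ and $H^1\subset L^4$. With (\ref{S1}) and (\ref{M3}) it gives $|\{\xi,h\}|_{n,-2}\le C\mu_0M_n$. Therefore
\begin{equation}
\|W\mathcal N\|_{-2}+\|\hat W\mathcal N\|_{-2}\le Ct^{-2+\eta/2}M_n . \label{S3}
\end{equation}

Next, write $\cK h=P\xi$ with $P=-F'\Omega\dth$. Then
\[
\hat W\cK h-\cK Wh=(\hat WP-PW)\xi-P\Delta^{-1}\sum_{J\ne\emptyset}\Delta_JW_{J^c}\xi .
\]
The right side contains only words of length less than $n$ applied to $\xi$. By (\ref{W1}), (\ref{S1}) and (\ref{M2}), its norm $\|\cdot\|_{-2}$ is at most $Ct^{-2}M_n$. In the same way, the last sum in (\ref{DW}), applied to $h$, has norm at most $C(n/t)\,t^{-2}M_n$.

By (\ref{DW}) and (\ref{Rem}), the family $(Wh)_{|W|=n}$ thus satisfies the hypotheses of Proposition \ref{Plin}, up to a constant factor. Hence
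\[
|h|_{n,-2}\le Ct^{-\eta/4}\,t^{-2+\eta}M_n ,
\]
which improves the second bound in (\ref{Boot}) if $t_0$ is large.

\emph{Step 4: The echo term.} We claim that
\begin{equation}
[\{\xi,w\}]_n\le Ct^{-\eta/2}\gamma_nM_n . \label{Echo}
\end{equation}
By (\ref{A4}) and (\ref{S2}) we always have $[\{\xi,w\}]_n\le Ct^{\eta/2}M_n$. This proves the claim if $n\ge t^{1+\eta}$, since then $\gamma_n\ge t^\eta$.

Suppose now that $n<t^{1+\eta}$, so that $n+1\le n_*$. By (\ref{A4}) and (\ref{S2}) it suffices to show that
\begin{equation}
[t\dth\xi]_j\le Ct^{-1/2}M_j,\qquad j\le n. \label{S4}
\end{equation}
Consider first a string with $m\ge1$. We use the factor $t$ to pay for one gradient and count $\dth$ as a letter, which leaves the length unchanged. Then (\ref{S2}) gives the bound $Ct^{-1+\eta/2}M_j$.

For words we use the identity
\[
t\dth\xi=\Omega^{-1}\big(tD\xi-Z_1\xi+a\partial_y\xi\big).
\]
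The function $D\xi$ vanishes on $\partial\DD$ and solves
\[
\Delta D\xi=-\cK h-\mathcal N+[\Delta,\Omega\dth]\xi ,
\]
where the commutator has order two. By (\ref{W1}), (\ref{S1}) and (\ref{S3}), $|\Delta D\xi|_{j,-2}\le Ct^{-2+\eta}M_j$. Hence (\ref{E2}) gives $|D\xi|_{j,0}\le Ct^{-2+\eta}M_j$. By (\ref{S1}) and (\ref{M4}),
\[
|Z_1\xi|_{j,0}\le Ct^{-2+\eta}M_{j+1}\le Ct^{-3/4+\eta}M_j .
\]
The term $a\partial_y\xi$ is covered by (\ref{S2}). This proves (\ref{S4}), and (\ref{Echo}) follows because $\gamma_n\ge t^{s-1}/2$.

\emph{Step 5: The strong norm.} Let $Y=t^{-m}\nabla^mW$ have length $n$, and put $G=Yh$. We apply (\ref{DW}) to $h$, then apply $t^{-m}\nabla^m$, and use (\ref{Rem}). The result is
\begin{equation}
\partial_tG+\Omega\,t^{-m}\nabla^m\dth Wh+\{\phi+\xi,G\}=E_1+E_2+E_3+E_4, \label{En}
\end{equation}
where
\begin{gather*}
E_2=\{\phi,G\}-\hat Y\{\phi,h\},\qquad E_3=\{\xi,G\}-\hat Y\{\xi,h\},\\
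E_4=-\hat Y\big(\{\xi,w\}+\cK h+\cR_T\big).
\end{gather*}
The term $E_1$ collects $-mG/t$, the contribution of the two sums in (\ref{DW}), and the terms in which $j\ge1$ gradients fall on $\Omega$. The second and third terms on the left of (\ref{En}) are orthogonal to $G$ in $L^2$. This follows from (\ref{Rot}) and from the vanishing of $\phi+\xi$ on $\partial\DD$.

The terms of $E_1$ in which $j$ gradients fall on $\Omega$ have norm at most
\[
\binom mjt^{-j}\|\nabla^j\Omega\|_{L^\infty}M_{n-j+1}.
\]
Thus the strings of length $n$ in $E_1$ contribute at most $C_*nM_n/t$, and the shorter ones are controlled by (\ref{M2}).

We expand $E_2$ by Lemma \ref{Lleib}(ii). For a string $Y'$ of length $k<n$, (\ref{Rot}) and (\ref{M4}) give
\[
\|\dth Y'h\|_0+t^{-1}\|\nabla Y'h\|_0\le3M_{k+1}.
\]
By (\ref{A3}), the terms with $|J_3|=n-1$ contribute at most $C_*nM_n/t$. The others contribute at most $t^{-1}\sum_{j\ge2}\binom nj\fa_jM_{n-j+1}$. Altogether,
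\[
\|E_1\|_0+\|E_2\|_0\le(C_*+Ct^{-\eta})\frac ntM_n .
\]

In $E_3$ we group the terms with the same set $J_3$, and put $j=n-|J_3|\ge1$. Each group has the form $v\cdot\nabla Y_{J_3}h$. If $j\le n/2$, (\ref{S1}), (\ref{M2}) and Sobolev's inequality give
\[
\|v\|_{L^\infty}\le CtM_{j+1},\qquad \|\nabla Y_{J_3}h\|_0\le tM_{n-j+1}.
\]
If $j>n/2$ they give
\[
\|v\|_{L^4}\le CM_j,\qquad \|\nabla Y_{J_3}h\|_{L^4}\le Ct^2M_{n-j+2}.
\]
All these indices are at most $n_*$. We apply the second estimate in (\ref{M3}), with $k=j-1$ in the first case and $k=n-j$ in the second. It yields $\|E_3\|_0\le Cn\,t^3\mu_0M_n$.

Finally, (\ref{Echo}), (\ref{S2}) and the bound for $\cR_T$ give $\|E_4\|_0\le Ct^{-\eta/2}\gamma_nM_n$.

Since $C_*n/t\le\gamma_n/4$, the right side of (\ref{En}) has norm at most $\gamma_nM_n/2$ if $t_0$ is large. By (\ref{M1}),
\[
\|G(t)\|_0\le\frac12\int_t^{2T}\gamma_nM_n\,d\tau\le\frac12M_n(t).
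\]
This improves the first bound in (\ref{Boot}).

\emph{Step 6: Passage to the limit.} We have proved that $\|\nabla^mh(t)\|_0\le t^mM_m(t)$ for all $m$ and all $t\ge t_0$, uniformly in $T$. The equation gives corresponding bounds for $\partial_th$. Along a sequence $T\to\infty$ the functions $h$ therefore converge in every $H^m$, locally uniformly in time. The limit defines a smooth solution $\omega=\omega_e+w+h$ of (\ref{Euler}) for $t\ge t_0$, with
\[
\|h(t)\|_{H^m}\le C_mt^{2m}e^{-t^s/s}.
\]
It extends to all real $t$ by global regularity. Estimates (\ref{R1}) and (\ref{R2}) follow from (\ref{A1}), since $u\cdot\nabla\psi_e=-\Omega\dth(\phi+\xi)$.

It remains to consider the profiles $\delta g_\infty$ with $0<\delta\le1$. The contraction in Lemma \ref{Lformal} is uniform in $\delta$, and its fixed point has norm $O(\delta)$. All the bounds for $\phi$, $w$ and $\cR$ thus acquire a factor $\delta$, and $K$ and $t_0$ can be chosen independent of $\delta$. The function $h/\delta$ solves (\ref{Rem}) with source $\cR_T/\delta$ and with the quadratic term multiplied by $\delta$. It therefore satisfies (\ref{Boot}). Hence $\|\omega^\delta(t_0)-\omega_e\|_{H^m}\le C_m\delta$ for every $m$, and continuous dependence on $[0,t_0]$ finishes the proof.
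\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By Lemma \ref{Lcoord}, $\Omega'$ has finitely many zeros. Trigonometric polynomials in $\theta$ without constant term, with coefficients in $G^{1+}$ supported away from these zeros and from $0,y_*$, satisfy Assumptions (A). They form a dense set.

Let $g_\infty\ne0$ be a small multiple of one of them. The Riemann-Lebesgue lemma gives $S_tg_\infty\rightharpoonup0$, while $\|S_tg_\infty\|_0=\|g_\infty\|_0$. By (\ref{R1}), $\omega(t)\rightharpoonup\omega_e$ and $\|\omega(t)-\omega_e\|_0\to\|g_\infty\|_0>0$, which excludes strong limits. Moreover, for large $t$,
\[
\tfrac12\|g_\infty\|_0^2\le\int(\omega-\omega_e)\,S_tg_\infty\le C\|u-u_e\|_0\|\nabla S_tg_\infty\|_0\le Ct\,\|u-u_e\|_0 .
\]
This is the lower bound.
\end{proof}

\end{document}
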